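\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\db}{\overline{d}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\wid}{width}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\repname}{}
\newtheorem*{rep}{\repname}
\newenvironment{restate}[1]{\renewcommand{\repname}{#1}\begin{rep}}{\end{rep}}
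\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Isometric extensions of Bernoulli actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1978, Rudolph classified the isometric extensions of a Bernoulli shift, and Kammeyer later did the same for $\ZZ^d$.
We solve this classification problem for every countably infinite amenable group, and we do so relative to an arbitrary ergodic factor.
The main step is a splitting theorem: if $\B$ is Bernoulli, then every ergodic distal extension of $\Z\times\B$ is the direct product of $\B$ with a distal extension of $\Z$.
Its proof uses Lott's relative Hamming covering numbers in place of the cocycle.
As an application, we show that two compact subgroups of the centralizer of a Bernoulli action are conjugate whenever they are isomorphic.
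\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Ornstein's theory shows that Bernoulli shifts are classified by entropy and that their factors are again Bernoulli.
Their extensions are harder to understand.
For instance, the $T,T^{-1}$ transformation is a K-automorphism and a zero entropy extension of a Bernoulli shift, but it is not Bernoulli \cite{Kal82}.
For isometric extensions there is a complete answer.
Rudolph proved that the weakly mixing ones are Bernoulli, and he classified the ergodic ones by entropy and some algebraic data \cite{Rud78,Rud83}.
Kammeyer extended this work to actions of $\ZZ^d$ \cite{Kam90,Kam92}.

Ornstein's theory holds for all countably infinite amenable groups \cite{OW87}, which raises the problem of classifying isometric extensions in that generality.
Some restriction on the group is needed.
On the free group of rank two, the low temperature Ising Markov chain is a mixing two-point extension of a Bernoulli action, but it is not even a factor of one \cite{Lyo17}.

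The usual way to pass from $\ZZ$ to an amenable group is the orbit transference method of Rudolph and Weiss \cite{RW00}; see \cite{DTW26} for a recent application to a different theorem of Rudolph.
The method needs as input a theorem for $\ZZ$ that holds relative to an arbitrary factor.
To our recollection, Rudolph's survey of the method \cite{Rud02} announces that weakly mixing isometric extensions of Bernoulli actions of amenable groups are Bernoulli.
We know of no published proof, but we do not claim that statement as new.
We know of no classification beyond $\ZZ^d$, and of no relative classification even for $\ZZ$.

Our approach comes from the slow entropy of Katok--Thouvenot \cite{KT97} and Ferenczi \cite{Fer97}.
Lott \cite{Lot22} relativized this theory by counting Hamming balls in the fibers of an extension, and showed that the count stays bounded exactly for isometric extensions.
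A fiberwise cover is a finite object, so it can be read off approximately from a finite window of the base.
It therefore survives small $\db$-perturbations of the base, which long products of a cocycle do not.
In this paper we use that observation to prove a relative splitting theorem, and we derive the classification from it.

\subsection{Definitions and notation}

Let $G$ be a countably infinite amenable group and let $K$ be a compact metrizable group.
A {\bf system} $\X=(X,\mu,T)$ is a measure-preserving action of $G$ on a standard probability space.
If $\Z$ is a factor of $\X$, we write $\cZ$ for its $\sigma$-algebra, $z$ for the image of $x$, and $\mu_z$ for the conditional measures, and we do likewise for other letters.
An isomorphism between two extensions of $\Z$ is {\bf over $\Z$} if it commutes with the factor maps.
Relative entropy is denoted by $h(\X\,|\,\Z)$, or by $h(P\,|\,\cZ)$ for a partition $P$.

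A {\bf Bernoulli system} is the shift on a product space with nontrivial base.
It is free and mixing.
By \cite{OW87}, it is determined up to isomorphism by its entropy, which lies in $(0,\infty]$, and its nontrivial factors are Bernoulli.
An extension $\X\to\Z$ is {\bf relatively Bernoulli} if $\X$ is isomorphic over $\Z$ to $\Z\times\B$, where $\B$ is Bernoulli or trivial.
It is {\bf weakly mixing} if the relatively independent product $\X\times_\Z\X$ is ergodic.

A cocycle $\alpha:G\times Y\to K$ defines the {\bf $K$-extension} $\Y\times_\alpha K$, with action $(y,k)\mapsto(T^gy,\alpha(g,y)k)$ and Haar measure in the second coordinate.
The group $K$ acts on it by right translations.
Its quotients $\Y\times_\alpha K/L$ by closed subgroups $L$ are the {\bf isometric} extensions of $\Y$.
A {\bf distal} extension is one reached by a countable transfinite tower of isometric extensions and inverse limits.

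Partitions are finite unless stated otherwise.
For a partition $P$ with label set $A$ and a finite set $F\subseteq G$, put $P^F(x)=(P(T^gx))_{g\in F}$.
We give $A^F$ the normalized Hamming metric $d$.

\begin{definition}[\cite{Lot22}]
For an extension $\pi:\X\to\Y$, let $\cov(\mu,P,F,\eps\,|\,\pi)$ be the least $C$ with the following property.
For all $y$ in a set of measure at least $1-\eps$, there are $C$ subsets of $A^F$ of diameter at most $\eps$ whose union contains $P^F(x)$ with $\mu_y$-probability at least $1-\eps$.
The extension has {\bf bounded complexity} along a F\o lner sequence $(F_n)$ if $\limsup_n\cov(\mu,P,F_n,\eps\,|\,\pi)<\infty$ for all $P$ and all $\eps>0$.
\end{definition}

\begin{theorem}[{\cite[Section 3]{Lot22}}]\label{thm:lott}
If $\X$ is ergodic, then $\X\to\Y$ is isometric if and only if it has bounded complexity along some, or equivalently every, F\o lner sequence.
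\end{theorem}

\subsection{Outline of results}

Section \ref{sec:basic} introduces a number attached to each partition whose vanishing characterizes relatively Bernoulli extensions.
In Section \ref{sec:bounded} we show, for $G=\ZZ$, that bounded complexity over a relatively Bernoulli extension, together with weak mixing, forces this number to vanish.
Section \ref{sec:distal} passes to all amenable groups and to distal extensions.

\begin{restate}{Theorem \ref{thm:split}}
Let $\B$ be Bernoulli and let $\X$ be an ergodic distal extension of $\Z\times\B$.
Let $\R$ be the maximal distal extension of $\Z$ in $\X$.
Then $\X$ is isomorphic to $\R\times\B$ over $\R$.
\end{restate}

In particular, a weakly mixing distal extension of a Bernoulli system is Bernoulli.
Also, the class of products of a zero entropy system with a Bernoulli system is closed under ergodic distal extensions.

Section \ref{sec:class} contains the classification.
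Fix an ergodic system $\Z$.
A {\bf $(\Z,K)$-system} is an ergodic $K$-extension of $\Z\times\B$ for some Bernoulli system $\B$.
Two such systems are {\bf equivalent} if there is an isomorphism between them over $\Z$ that commutes with $K$.
In a $(\Z,K)$-system, the factor $\R$ has the form $\Z\times_\rho K/N$ for a closed normal subgroup $N$ and a cocycle $\rho$, whose cohomology class we denote by $[\rho]$.

\begin{restate}{Theorem \ref{thm:class}}
The triple $(h(\B),N,[\rho])$ is a complete invariant for the equivalence of $(\Z,K)$-systems.
Every triple with $h(\B)\in(0,\infty]$ and $\Z\times_\rho K/N$ ergodic occurs.
\end{restate}

Taking $\Z$ trivial solves the problem stated above.

\begin{restate}{Corollary \ref{cor:iso}}
The ergodic isometric extensions of Bernoulli systems are classified by entropy together with a tuple $(K,L,N,\rho)$.
Here $L\le K$ is closed and contains no nontrivial normal subgroup of $K$, the subgroup $N\le K$ is closed and normal, and $\rho:G\to K/N$ is a homomorphism with dense image.
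Two tuples are identified when a continuous isomorphism $K\to\wt K$ takes $L$ to $\wt L$, $N$ to $\wt N$, and $\rho$ to a conjugate of $\wt\rho$.
\end{restate}

\begin{restate}{Corollary \ref{cor:cent}}
Every compact metrizable group embeds continuously in the centralizer of every Bernoulli system, and the embedding is unique up to conjugation in the centralizer.
\end{restate}

Two further ingredients deserve credit.
Keeping the well-matched blocks of a coupling and recoupling the others is the idea behind Rudolph's nesting procedure \cite{Rud78}.
We are able to reduce that procedure to a single inequality because of Austin's weak Pinsker theorem \cite{Aus18}, which we also use in the classification.

\section{Basic properties}\label{sec:basic}

In this section and the next, $G=\ZZ$, all systems are ergodic, and $\Z$ is aperiodic.
We write $P^n$ for $P^{[0,n)}$, and $\mu_z^n$ for the law of $P^n$ under $\mu_z$.

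\subsection{Background on relative entropy theory}

Let $\db(\nu,\nu')$ be the least expected value of $d$ over all couplings of $\nu$ and $\nu'$.
This is a jointly convex metric, and it is at most the total variation distance.
Optimal couplings are always chosen measurably.
We write $D$ for Kullback--Leibler divergence and $I$ for mutual information.

Marton's inequality \cite{Mar96} says that if $\beta$ is a product measure on $A^m$, then for every probability measure $\lambda$ on $A^m$,
\begin{equation}\label{eq:marton}
\db(\lambda,\beta)\ \le\ \sqrt{D(\lambda\|\beta)/2m}.
\end{equation}
The case $m=1$ is Pinsker's inequality.
For factors $\X\to\V\to\Z$, subadditivity and the addition formula for entropy give
\begin{equation}\label{eq:ent}
H(P^n\,|\,\cV)\ \ge\ n\,h(P\,|\,\cV)\ \ge\ n\,h(P\,|\,\cZ)-n\,h(\V\,|\,\Z).
\end{equation}
The extension $\X\to\Z$ is {\bf relatively K} if every intermediate factor $\V\ne\Z$ has $h(\V\,|\,\Z)>0$.
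In that case, the relative Rokhlin--Sinai theorem (see \cite{RW00}) gives, for every partition $Q$,
\begin{equation}\label{eq:K}
H\Big(Q\ \Big|\ \cZ\vee\bigvee_{t\ge m}T^tQ\Big)\ \longrightarrow\ H(Q\,|\,\cZ)\qquad\text{as }m\to\infty.
\end{equation}

We also need the following two theorems.

\begin{theorem}[\cite{Aus18}]\label{thm:austin}
For every extension $\X\to\Z$ and every $\theta>0$, there is an intermediate factor $\V$ such that $h(\V\,|\,\Z)<\theta$ and $\X\to\V$ is relatively Bernoulli.
\end{theorem}

\begin{theorem}[\cite{Tho75}; see also \cite{Kie84,Aus18}]\label{thm:thouvenot}
Suppose that $P$ is relatively very weak Bernoulli, that is,
\[
\E\,\db\big(\law(P^n\,|\,P^{(-\infty,0)}\vee\cZ),\ \mu_z^n\big)\ \longrightarrow\ 0.
\]
Then the factor generated by $P$ and $\cZ$ is relatively Bernoulli over $\Z$.
\end{theorem}

\subsection{The width of a partition}

Fix an extension $\X\to\Z$.
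The next definition is a quantitative form of relative extremality, as used in \cite{Aus18}.

\begin{definition}
A {\bf $\delta$-pair of length $n$} for $P$ is a random triple $(z,\nu,\nu')$ such that $z$ has the law of $\Z$, and $\nu,\nu'$ are probability measures on $A^n$ satisfying
\[
\E[\nu\,|\,z]=\E[\nu'\,|\,z]=\mu_z^n,\qquad \E D(\nu\|\mu_z^n)\le\delta n,\qquad \E D(\nu'\|\mu_z^n)\le\delta n.
\]
A number $s\in[0,1]$ is {\bf admissible} if for every $\eta>0$ there is $\delta>0$ such that all $\delta$-pairs of sufficiently large length satisfy
\[
\E\big(\db(\nu,\nu')-s\big)^+\ \le\ \eta.
\]
The admissible numbers form a closed interval containing $1$.
Its left endpoint is the {\bf width} of $P$, written $\wid(P)$.
\end{definition}

Every $\delta$-pair has a {\bf lift} $(x,x')$ to $X\times X$, defined as follows.
Put $W=(\nu,\nu')$.
Given $(z,W)$, draw $x$ and $x'$ independently, with respective densities $(\nu/\mu_z^n)\circ P^n$ and $(\nu'/\mu_z^n)\circ P^n$ relative to $\mu_z$.
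Then $x$ has law $\mu$, the conditional law of $P^n(x)$ is $\nu$, and $I(x;W\,|\,z)\le\delta n$.
By the chain rule,
\begin{equation}\label{eq:lift}
I(x;W\,|\,v)\ \le\ \delta n
\end{equation}
for the image $v$ of $x$ in any intermediate factor.
The same statements hold for $x'$.

\begin{lemma}\label{lem:blocks}
Let $\X\to\V$ be relatively Bernoulli, let $P$ be a partition, and let $\eta>0$.
There are $\delta>0$ and $k_0$ with the following property.
If $k\ge k_0$, $n=qk$, $x$ has law $\mu$, and $I(x;W\,|\,v)\le\delta n$, then
\[
\E\,\db\Big(\law(P^n(x)\,|\,v,W),\ \bigotimes_{i=0}^{q-1}\mu^k_{T^{ik}v}\Big)\ \le\ \eta.
\]
\end{lemma}

\begin{proof}
Write $\X=\V\times\B$.
There are a partition $Q$ of the base of $\B$, an integer $r$, and a partition $\wt P$ that is a function of $v$ and $Q^{[-r,r]}$, such that $\mu\{P\ne\wt P\}<\eta/4$.
Replacing $P$ by $\wt P$ in both arguments changes the left side by at most $\eta/2$.

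Suppose that $k\ge2r$.
Given $v$, the name $Q^{[-r,n+r)}(x)$ has a product law.
By \eqref{eq:marton}, its law given $(v,W)$ can be coupled to that product law with at most $n\sqrt\delta$ mismatches on average.
Each mismatch affects at most $2r+1$ symbols of $\wt P^n$.
Hence
\[
\E\,\db\big(\law(\wt P^n(x)\,|\,v,W),\ \law(\wt P^n(x)\,|\,v)\big)\ \le\ (2r+1)\sqrt\delta.
\]
Given $v$, the $\wt P$-names on the intervals $[ik+r,(i+1)k-r)$ are independent.
So $\law(\wt P^n(x)\,|\,v)$ is within $2r/k$ of the product of its $k$-block marginals.
Now choose $\delta$ and $k_0\ge 2r$ with $(2r+1)\sqrt\delta+2r/k_0\le\eta/2$.
\end{proof}

\begin{proposition}\label{prop:width}
The extension $\X\to\Z$ is relatively Bernoulli if and only if every partition has width zero.
Consequently, relative Bernoullicity over $\Z$ passes to intermediate factors and to increasing joins.
\end{proposition}

\begin{proof}
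If $\X\to\Z$ is relatively Bernoulli, apply Lemma \ref{lem:blocks} with $\V=\Z$ and $q=1$ to the lift of a $\delta$-pair.
It shows that $\nu$ and $\nu'$ are both close to $\mu_z^n$ on average, so the width is zero.

Conversely, suppose that all widths vanish.
Take $\V$ from Theorem \ref{thm:austin} with $\theta=1$.
By the relative Krieger theorem \cite{DP02}, $\V$ is generated by $\cZ$ and a finite partition $P$.
Put $\nu=\law(P^n\,|\,P^{(-\infty,0)}\vee\cZ)$ and $\nu'=\mu_z^n$.
Since
\[
\E D(\nu\|\mu_z^n)=H(P^n\,|\,\cZ)-n\,h(P\,|\,\cZ)=o(n),
\]
the hypothesis of Theorem \ref{thm:thouvenot} holds.
Thus $\V\to\Z$ is relatively Bernoulli, and so is $\X\to\Z$.

The assertion about factors is now immediate.
For joins, suppose that $\mu\{P\neq\wt P\}\le\eta$.
Lift a $\delta$-pair for $P$, and take the conditional laws of $\wt P^n(x)$ and $\wt P^n(x')$ given $(z,W)$.
They form a $\delta$-pair for $\wt P$, and each is within $\eta$ of the original measure on average.
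Therefore a limit of partitions of width zero has width zero.
\end{proof}

\section{Extensions of bounded complexity}\label{sec:bounded}

This section proves the following result for $G=\ZZ$.

\begin{theorem}\label{thm:core}
Consider factors $\X\to\Y\to\Z$.
Suppose that $\Y\to\Z$ is relatively Bernoulli, that $\X\to\Y$ has bounded complexity along the intervals $[0,k)$, and that $\X\to\Z$ is weakly mixing.
Then $\X\to\Z$ is relatively Bernoulli.
\end{theorem}

We assume these hypotheses for the rest of the section and write $\Y=\Z\times\B$.
The plan is to bound the width by the distance between two \emph{independent} conditional measures, and then to use the fiberwise covers to show that this distance is smaller than the width by a definite factor, up to a small error.

\subsection{Covers and collisions}

Let $P$ be a partition and let $0<\eps\le1/8$.
Bounded complexity provides a number $C=C(P,\eps)$ with the following property.
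For all large $k$, there is a measurable map $y\mapsto\cC(y)$ such that each $\cC(y)$ is a family of at most $C$ disjoint subsets of $A^k$ of diameter at most $\eps$, and
\begin{equation}\label{eq:cover}
\mu\Big\{x:P^k(x)\in\bigcup\cC(y)\Big\}\ \ge\ 1-2\eps.
\end{equation}
There are only finitely many such families, so measurability presents no difficulty.
Put $c=1/(4C)$.

Suppose that two random words $w,w'$ are conditionally independent and identically distributed given some random variable, and that this variable determines such a family $\cC$.
Let $p_1,\dots,p_C$ be the conditional probabilities of the members of $\cC$.
Since $\E\sum p_\ell^2\ge(\E\sum p_\ell)^2/C$, we have
\begin{equation}\label{eq:collide}
\Pr\Big\{w\in\bigcup\cC\Big\}\ge\frac12\qquad\Longrightarrow\qquad\Pr\{d(w,w')\le\eps\}\ge c.
\end{equation}

\begin{lemma}\label{lem:K}
The extension $\X\to\Z$ is relatively K.
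\end{lemma}

\begin{proof}
Let $\V$ be an intermediate factor with $h(\V\,|\,\Z)=0$.
For a partition $Q$ of the base of $\B$, inequality \eqref{eq:ent} gives $H(Q^n\,|\,\cV)\ge nH(Q)$.
So $\B$ is independent of $\V$.
If $P$ is $\cV$-measurable, it follows that the law of $P^k$ given $y$ is $\mu_z^k$.
By \eqref{eq:cover} and \eqref{eq:collide}, for all large $k$ we have $d(P^k(x),P^k(x'))\le\eps$ on a subset of $\X\times_\Z\X$ of measure at least $c$.

Since $\X\times_\Z\X$ is ergodic, this distance converges almost surely to the probability that $P(x)\ne P(x')$.
That probability is therefore at most $\eps$ for every $\eps>0$.
Hence $P$ is $\cZ$-measurable, and $\V=\Z$.
\end{proof}

\subsection{Reduction to independent pairs}

Fix $P$.
For an intermediate factor $\X\to\V\to\Z$, define
\[
f_n(v,v')\ =\ \db(\mu_v^n,\mu_{v'}^n)
\]
on the ergodic system $\V\times_\Z\V$.
A coupling on a long interval restricts to couplings on its subintervals, so $(nf_n)$ is a superadditive sequence of functions.
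By Kingman's theorem, $f_n$ converges in $L^1$ to a constant, which we call $\Delta(\V)$.

\begin{lemma}\label{lem:indep}
If $\X\to\V$ is relatively Bernoulli, then $\wid(P)\le\Delta(\V)$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(\V)$ and fix $\eta>0$.

{\bf Step 1: parameters.}
Take $\delta_1$ and $k_0$ from Lemma \ref{lem:blocks}, and fix $k\ge k_0$ with $\int|f_k-\Delta|\le\eta$.
Choose a partition $Q$ of $V$ such that $\mu_v^k$ varies by at most $\eta$ in total variation on each cell.
Then there is a function $\phi$ with values in $[0,1]$ such that
\[
|f_k(v,v')-\Delta|\ \le\ \phi(Q(v),Q(v'))\ \le\ |f_k(v,v')-\Delta|+2\eta.
\]
The integral of $\phi(Q(v),Q(v'))$ over $\V\times_\Z\V$ is at most $3\eta$.
By Lemma \ref{lem:K}, we can choose $m$ so that the two sides of \eqref{eq:K} differ by at most $\eta^2$.
Put $\delta=\min(\delta_1,\eta^2/mk)$.

Consider a $\delta$-pair of length $n=qk$.
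Let $(x,x')$ be its lift, let $v,v'$ be the images in $\V$, and put $Q_i=Q(T^{ik}v)$ and $Q_i'=Q(T^{ik}v')$.

{\bf Step 2: the blocks are nearly independent of $W$.}
Let $J$ be a residue class modulo $m$ in $\{0,\dots,q-1\}$.
The choice of $m$ gives $H((Q_i)_{i\in J}\,|\,z)\ge\sum_{i\in J}(H(Q_i\,|\,z)-\eta^2)$.
Therefore
\[
\sum_{i\in J}I(Q_i;W\,|\,z)\ \le\ |J|\eta^2+I\big((Q_i)_{i\in J};W\,|\,z\big)\ \le\ |J|\eta^2+\delta n.
\]
Summing over $J$ shows that the average of $I(Q_i;W\,|\,z)$ over $i$ is at most $2\eta^2$.
By Pinsker's inequality, the total variation distance between $\law(Q_i\,|\,z,W)$ and $\law(Q_i\,|\,z)$ is at most $\eta$, in expectation and on average over $i$.
The same holds for $Q'_i$.
Since $Q_i$ and $Q_i'$ are independent given $(z,W)$, we obtain
\begin{equation}\label{eq:avg}
\frac1q\sum_i\E\,|f_k(T^{ik}v,T^{ik}v')-\Delta|\ \le\ \frac1q\sum_i\E\,\phi(Q_i,Q_i')\ \le\ 5\eta.
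\end{equation}

{\bf Step 3: conclusion.}
Let $e$ be the $\db$-distance appearing in Lemma \ref{lem:blocks}, and let $e'$ be the same quantity for $x'$.
By \eqref{eq:lift}, both have expectation at most $\eta$.
Given $(z,W)$, the measure $\nu$ is the average of $\law(P^n(x)\,|\,v,W)$, and similarly for $\nu'$.
Convexity and the triangle inequality give
\[
\db(\nu,\nu')\ \le\ \E\Big[e+e'+\frac1q\sum_if_k(T^{ik}v,T^{ik}v')\ \Big|\ z,W\Big].
\]
Together with \eqref{eq:avg}, this yields $\E(\db(\nu,\nu')-\Delta)^+\le7\eta$.

Finally, a $(\delta/2)$-pair of any length $n\ge k$ restricts to a $\delta$-pair of length $k\lfloor n/k\rfloor$.
The discarded coordinates contribute at most $k/n$ to the distance.
So $\Delta$ is admissible.
\end{proof}

\subsection{Improving the coupling}

\begin{lemma}\label{lem:improve}
Let $\eps$ and $c$ be as above, let $s\ge\eps$ be admissible, and let $\eta>0$.
There is $\theta>0$ such that every intermediate factor $\V$ with $h(\V\,|\,\Z)<\theta$ satisfies
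\[
\Delta(\V)\ \le\ c\eps+(1-c)s+\eta.
\]
\end{lemma}

\begin{proof}
{\bf Step 1: parameters.}
Choose $\delta>0$, and then a large $k$, so that every $\delta$-pair of length $k$ satisfies $\E(\db(\nu,\nu')-s)^+\le\eta$, a cover $\cC$ as in \eqref{eq:cover} exists, and
\begin{equation}\label{eq:k}
H(P^k\,|\,\cZ)-k\,h(P\,|\,\cZ)+\log2\ \le\ \delta k/2.
\end{equation}
The map $\cC$ takes finitely many values.
So, outside a set of measure $\eps$, it agrees with a map $\cC'(z,Q^{[-r,r]}(x))$ taking values among those of $\cC$, for some partition $Q$ of the base of $\B$ and some $r$.
Choose $\theta\le\delta/2$ with $2k(2r+1)\sqrt\theta\le\eps$.
Let $h(\V\,|\,\Z)<\theta$ and $n=qk\ge2r$.
We will construct a coupling of $\mu_v^n$ and $\mu_{v'}^n$.

{\bf Step 2: matching a positive fraction of the blocks.}
Let $\beta$ be the law of $Q^{[-r,n+r)}$, which is a product measure, and let $\beta_v$ be its law given $v$.
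By \eqref{eq:ent}, $\E D(\beta_v\|\beta)\le(n+2r)\theta$.
By \eqref{eq:marton}, $\E\,\db(\beta_v,\beta)\le\sqrt\theta$.
Draw $x$ from $\mu$ together with a word $u$ so that, given $v$, the pair $(Q^{[-r,n+r)}(x),u)$ is an optimal coupling of $\beta_v$ and $\beta$.
Then $u$ is independent of $v$.

Now take two copies $(v,x)$ and $(v',x')$ that are conditionally independent given $(z,u)$.
Because $u$ is independent of $v$, the pair $(v,v')$ has the law of $\V\times_\Z\V$ and is independent of $u$.
Consequently $\law(x\,|\,v,v')=\mu_v$ and $\law(x'\,|\,v,v')=\mu_{v'}$.

Cut $w=P^n(x)$ and $w'=P^n(x')$ into blocks $w_i,w_i'\in A^k$, where $0\le i<q$.
Let $\iota$ be a uniformly random index, independent of everything else.
The $Q$-name of $x$ differs from $u$ in at most $2n\sqrt\theta$ places on average.
So the two agree on $[\iota k-r,\iota k+r]$ except with probability at most $2k(2r+1)\sqrt\theta\le\eps$.
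It follows that
\[
\Pr\Big\{w_\iota\in\bigcup\cC'\big(T^{\iota k}z,\ u_{[\iota k-r,\iota k+r]}\big)\Big\}\ \ge\ 1-4\eps\ \ge\ \frac12.
\]
This family is determined by $(\iota,z,u)$, and given these variables the words $w_\iota,w'_\iota$ are independent and identically distributed.
By \eqref{eq:collide}, the set $\Gamma=\{i:d(w_i,w_i')\le\eps\}$ satisfies
\[
p\ :=\ \Pr\{\iota\in\Gamma\}\ \ge\ c.
\]

{\bf Step 3: recoupling the other blocks.}
Put $U=(v,v',\Gamma)$.
Order the indices by listing $\Gamma$ first and its complement second, each in increasing order.
Let $\nu_i$ be the conditional law of $w_i$ given $U$ and the blocks of $w$ that precede it in this order.
Define $\nu_i'$ in the same way from $w'$.

Construct new words $\hat w,\hat w'$ as follows.
Keep $U$, and keep the blocks $w_i,w_i'$ for $i\in\Gamma$.
Then, for each $i\notin\Gamma$ in turn, draw $(\hat w_i,\hat w_i')$ from an optimal coupling of $\nu_i$ and $\nu_i'$, evaluated at the blocks already constructed.
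By induction, $(U,\hat w)$ has the same law as $(U,w)$, and $(U,\hat w')$ has the same law as $(U,w')$.
In particular, given $(v,v')$, the pair $(\hat w,\hat w')$ is a coupling of $\mu_v^n$ and $\mu_{v'}^n$.
From now on, all the $\nu_i$ and $\nu_i'$ are evaluated at the new words.

{\bf Step 4: the cost.}
We have $\E[\nu_i\,|\,z]=\mu^k_{T^{ik}z}$.
The order of the blocks is determined by $U$, so the chain rule gives
\[
\sum_i\E D\big(\nu_i\,\|\,\mu^k_{T^{ik}z}\big)\ =\ qH(P^k\,|\,\cZ)-H(w\,|\,U).
\]
Since $\Gamma$ takes at most $2^q$ values, \eqref{eq:ent} gives
\[
H(w\,|\,U)\ \ge\ H(P^n\,|\,\cV)-q\log2\ \ge\ n\,h(P\,|\,\cZ)-n\theta-q\log2.
\]
By \eqref{eq:k}, the sum of the divergences is at most $\delta n$.
The same bound holds for the $\nu'_i$.
Hence $(T^{\iota k}z,\nu_\iota,\nu'_\iota)$ is a $\delta$-pair of length $k$, and
\[
\int f_n\ \le\ \E\,d(\hat w,\hat w')\ \le\ p\eps+\E\big[1_{\iota\notin\Gamma}\,\db(\nu_\iota,\nu_\iota')\big]\ \le\ p\eps+(1-p)s+\eta.
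\]
As $p\ge c$ and $s\ge\eps$, the right side is at most $c\eps+(1-c)s+\eta$.
Let $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Fix $P$ and $0<\eps\le1/8$, and put $s=\max(\wid(P),\eps)$.
Given $\eta>0$, take $\theta$ from Lemma \ref{lem:improve} and $\V$ from Theorem \ref{thm:austin}.
By Lemmas \ref{lem:indep} and \ref{lem:improve},
\[
\wid(P)\ \le\ \Delta(\V)\ \le\ c\eps+(1-c)s+\eta.
\]
The constant $c>0$ does not depend on $\eta$, so letting $\eta\to0$ gives $\wid(P)\le\eps$.
Thus every width is zero, and Proposition \ref{prop:width} applies.
\end{proof}

\section{Distal extensions}\label{sec:distal}

From now on, $G$ is any countably infinite amenable group.

\subsection{Background on distality and transference}

We use the following parts of the Furstenberg--Zimmer theory \cite{Fur77,Zim76a,Zim76b,Gla03}.
Let $\X\to\Z$ be an ergodic extension.
\begin{enumerate}
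\item There is a maximal distal extension $\R$ of $\Z$ in $\X$.
It is the unique intermediate factor such that $\R\to\Z$ is distal and $\X\to\R$ is weakly mixing.
\item A distal extension and a weakly mixing extension of $\Z$ inside $\X$ are relatively independent over $\Z$.
\item If $\X\to\Z$ is distal, then $h(\X\,|\,\Z)=0$, and $\X$ is distal over every intermediate factor.
\end{enumerate}

Suppose that $\Z$ is free and ergodic.
By \cite{OW80,CFW81}, there is a measurable map $\gamma:Z\to G$ such that $Sz=T^{\gamma(z)}z$ is an aperiodic automorphism with the same orbits as $G$.
On any extension of $\Z$, the formula $Sx=T^{\gamma(z)}x$ again defines an automorphism with the same orbits as $G$.
The next lemma collects the standard facts about this construction.

\begin{lemma}\label{lem:transfer}
A $\sigma$-algebra containing $\cZ$ is $G$-invariant if and only if it is $S$-invariant.
For factors $\X\to\Y\to\Z$, the extension $\X\to\Y$ is weakly mixing, or relatively Bernoulli, for $G$ if and only if it is so for $S$.
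If it is isometric for $G$, then it is isometric for $S$.
If $\X$ is ergodic, the two relative entropies agree.
\end{lemma}

\begin{proof}
We have $T^gx=S^{t(g,z)}x$, where $t(\cdot,z):G\to\ZZ$ is a bijection depending only on $z$.
This gives the first claim, and it shows that the two actions have the same orbits on $\X\times_\Y\X$.
Relative Bernoullicity means that there is a random variable $\xi$ whose translates $\xi(T^gx)$ are i.i.d.\ and independent of $y$, and together with $y$ determine $x$.
Reindexing by $t(\cdot,z)$ preserves this property.
A skew product with cocycle $\alpha$ is a skew product for $S$ with the function $y\mapsto\alpha(\gamma(z),y)$.
The statement about entropy is due to Rudolph and Weiss \cite{RW00}.
\end{proof}

It follows that Theorem \ref{thm:austin} and the last sentence of Proposition \ref{prop:width} hold for ergodic $G$-systems over a free base.

\subsection{The splitting theorem}

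\begin{theorem}\label{thm:split}
Let $\B$ be Bernoulli and let $\X$ be an ergodic distal extension of $\Z\times\B$.
Let $\R$ be the maximal distal extension of $\Z$ in $\X$.
Then $\X$ is isomorphic to $\R\times\B$ over $\R$.
\end{theorem}

\begin{proof}
By facts (1)--(3), $\R$ is independent of $\B$, the extension $\X\to\R\times\B$ is distal, and $\X\to\R$ is weakly mixing.
So we may replace $\Z$ by $\R$ and assume that $\X\to\Z$ is weakly mixing.
Since $h(\X\,|\,\Z)=h(\B)$, it suffices to show that $\X\to\Z$ is relatively Bernoulli.

{\bf Step 1: $\Z$ is free.}
Pass to $S$ by Lemma \ref{lem:transfer}.
Let $(\X_\xi)$ be a tower of isometric extensions from $\Z\times\B$ to $\X$.
Each $\X_\xi\to\Z$ is weakly mixing.
By transfinite induction, each is relatively Bernoulli: at successor stages use Theorems \ref{thm:lott} and \ref{thm:core}, and at limit stages use Proposition \ref{prop:width}.

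{\bf Step 2: the general case.}
Choose a Bernoulli factor $\B_0$ of $\B$ with $h(\B_0)<h(\B)$, and apply Theorem \ref{thm:austin} over the free factor $\Z\times\B_0$.
This gives a splitting $\X=\V\times\D$ with $\cZ\subseteq\cV$ and $h(\V\,|\,\Z)<h(\B)$.
The last inequality forces $\D$ to be nontrivial, so it is Bernoulli.

Let $\D'$ be an independent copy of $\D$.
The system $\X\times\D'$ is distal over $(\Z\times\D')\times\B$.
It is weakly mixing over the free factor $\Z\times\D'$, because $(\X\times_\Z\X)\times\D'$ is ergodic.
By Step 1, it is relatively Bernoulli over $\Z\times\D'$, and hence so is the intermediate factor $\V\times\D'$.
Thus $\V\times\D'$ is relatively Bernoulli over $\Z$.
It is isomorphic to $\X$ over $\Z$, which finishes the proof.
\end{proof}

\section{Classification}\label{sec:class}

\subsection{The invariants}

Fix an ergodic system $\Z$.
A change of coordinates $(y,k)\mapsto(y,u(y)k)$ in a $K$-extension replaces the cocycle by a cohomologous one and commutes with the action of $K$.

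\begin{lemma}\label{lem:normal}
Let $\X=(\Z\times\B)\times_\alpha K$ be ergodic.
There are a closed normal subgroup $N\le K$ and a cocycle $\rho:G\times Z\to K/N$ with the following property.
After a change of coordinates, $\alpha(g,(z,b))N=\rho(g,z)$, and $(z,b,k)\mapsto(z,kN)$ is the factor map onto the maximal distal extension $\R=\Z\times_\rho K/N$ of $\Z$ in $\X$.
The triple $(h(\B),N,[\rho])$ is invariant under equivalence.
\end{lemma}

\begin{proof}
The group $K$ acts on $\X$ by automorphisms over $\Z$, so it preserves $\R$.
By fact (2), $\R$ and $\Z\times\B$ generate $\R\times\B$.
This is a $K$-invariant intermediate factor of an ergodic $K$-extension, so it equals $\X/N$ for a closed normal subgroup $N$ \cite{Zim76a,Gla03}.
The group $K/N$ acts freely on $\R\times\B$, trivially on $\B$, and with quotient $\Z\times\B$.
Therefore it acts freely on $\R$ with quotient $\Z$, which means that $\R=\Z\times_\rho K/N$ for some $\rho$.

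The factor map $\X\to\R$ commutes with $K$, so it has the form $(y,k)\mapsto(z,u(y)kN)$ for a measurable $u:Z\times B\to K$.
This $u$ is the required change of coordinates.

An equivalence preserves $h(\B)=h(\X\,|\,\Z)$ and the factor $\R$.
It therefore preserves the kernel $N$ of the action of $K$ on $\R$.
The induced isomorphism between the two factors has the form $(z,kN)\mapsto(z,\psi(z)kN)$, so it preserves $[\rho]$.
\end{proof}

By fact (1), taking the product of $\X$ with a Bernoulli system on which $K$ acts trivially does not change $N$ or $[\rho]$.

\begin{theorem}\label{thm:class}
The triple $(h(\B),N,[\rho])$ is a complete invariant for the equivalence of $(\Z,K)$-systems.
Every triple with $h(\B)\in(0,\infty]$ and $\Z\times_\rho K/N$ ergodic occurs.
\end{theorem}

We first prove uniqueness up to Bernoulli direct factors, and then show that such factors can be split off.

\subsection{Stable uniqueness}

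\begin{proposition}\label{prop:stable}
Let $\X$ and $\wt\X$ be $(\Z,K)$-systems with Bernoulli factors $\B$ and $\wt\B$, and suppose that they have the same $N$ and $[\rho]$.
Then $\X\times\wt\B$ and $\wt\X\times\B$ are equivalent.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:normal}, we may assume that the cocycles $\alpha$ and $\wt\alpha$ both reduce to $\rho$ modulo $N$.
Let $K_2=\{(k,\wt k)\in K\times K:kN=\wt kN\}$ and put
\[
\W\ =\ (\Z\times\B\times\wt\B)\times_{(\alpha,\wt\alpha)}K_2\ =\ \X\times_\R\wt\X.
\]
Let $K$ act on $\W$ by diagonal right translations, and put $\wt\Y=\Z\times\wt\B$.
The quotient $\W_0=\W/K$ is an isometric extension of $\wt\Y\times\B$.
Using $k\wt k^{-1}$ and $\wt k$ as coordinates on $K_2$, we see that
\begin{equation}\label{eq:W}
\W\ =\ \W_0\times_{\wt\alpha}K,
\end{equation}
where the cocycle $\wt\alpha$ depends only on the factor $\wt\Y$.

By Theorem \ref{thm:split}, $\X$ is isomorphic to $\R\times\B$ over $\R$.
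So $\W\times_{\wt\X}\W$ is isomorphic to $\wt\X\times\B\times\B$ and is ergodic.
By \eqref{eq:W}, it has $\W_0\times_{\wt\Y}\W_0$ as a factor.
Hence $\W_0\to\wt\Y$ is weakly mixing.

Now apply Theorem \ref{thm:split} again, with $\wt\Y$ in place of $\Z$.
It shows that $\W_0$ is isomorphic to $\wt\Y\times\B$ over $\wt\Y$.
Substituting into \eqref{eq:W} gives an equivalence between $\W$ and $\wt\X\times\B$.
By symmetry, $\W$ is also equivalent to $\X\times\wt\B$.
\end{proof}

\subsection{Cocycles of small entropy}

The next lemma refines the familiar fact that a cocycle of an automorphism is cohomologous to one with values in a countable dense subgroup.

\begin{lemma}\label{lem:small}
Let $S$ be an ergodic aperiodic automorphism of $(Y,\mu)$, let $a:Y\to K$ be measurable, and let $\eta>0$.
There is a measurable $u:Y\to K$ such that $a'(y)=u(Sy)a(y)u(y)^{-1}$ takes countably many values and has Shannon entropy less than $\eta$.
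\end{lemma}

\begin{proof}
Give $K$ a bi-invariant metric, and choose finite $2^{-j}$-dense sets $D_j\subseteq K$ for $j\ge1$.
Choose sets $Y=A_0\supseteq A_1\supseteq\cdots$ of positive measure with null intersection.
Regard $a(y)$ as a label on the edge from $y$ to $Sy$, and say that this edge has level $j$ if $y\in A_j\setminus A_{j+1}$.
We take the measures $\mu(A_j)$ to decrease so fast that
\[
H(\text{level})+\sum_{j\ge1}\mu(A_j)\log|D_j|\ <\ \eta.
\]
Deleting the edges of level at least $j$ cuts almost every orbit into finite pieces, which we call $j$-segments.

First choose $u$ along each $1$-segment so that all labels of level $0$ become the identity.
At stage $j\ge1$, process the $j$-segments inside each $(j+1)$-segment from left to right, leaving the first one alone.
Suppose that the edge entering the current $j$-segment has label $b$.
Choose $\kappa$ within $2^{-j}$ of the identity such that $\kappa b\in D_j$, and multiply $u$ on the left by $\kappa$ at the first point of the segment.
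At its later points, multiply $u$ by the conjugates of $\kappa$ that leave the internal labels unchanged.

Stage $j$ moves $u$ by at most $2^{-j}$, puts all labels of level $j$ in $D_j$, and does not change labels of lower level.
So the functions $u$ converge uniformly, and the limit has the required property.
\end{proof}

\begin{proposition}\label{prop:peel}
Let $\X$ be a $(\Z,K)$-system with Bernoulli factor $\B$, and let $0<\theta\le h(\B)$ be finite.
Then $\X$ is equivalent to $\X^0\times\B^1$, where $\B^1$ is Bernoulli and $\X^0$ is a $(\Z,K)$-system whose Bernoulli factor $\B^0$ has entropy less than $\theta$.
\end{proposition}

\begin{proof}
Let $\Y=\Z\times\B$.
Choose a Bernoulli direct factor $\B_0$ of $\B$ with entropy less than $\theta/3$, and construct $S$ from the free factor $\F=\Z\times\B_0$.
On $\X$ it acts by $S(y,k)=(Sy,a(y)k)$.
By Lemma \ref{lem:small}, we may assume that $H(a)<\theta/3$.
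The factor $\Y_1$ generated by $\F$ and $a$ then satisfies $h(\Y_1\,|\,\F)<\theta/3$.
The whole cocycle $\alpha$ is $\Y_1$-measurable, since $\alpha(g,y)$ is the cocycle generated by $a$ evaluated at an $\F$-measurable time.

Theorem \ref{thm:austin} gives a splitting $\Y=\Y^0\times\B^1$, where $\Y^0$ contains $\Y_1$ and $h(\Y^0\,|\,\Y_1)<\theta/3$.
Thus $\X=\X^0\times\B^1$ with $\X^0=\Y^0\times_\alpha K$.
As an intermediate factor of $\Y\to\F$, the system $\Y^0$ is relatively Bernoulli over $\F$.
Hence $\Y^0=\Z\times\B^0$ with $0<h(\B^0)<\theta$.
Since $\theta\le h(\B)$, the factor $\B^1$ is nontrivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
{\bf Step 1: completeness.}
Suppose that $\X$ and $\wt\X$ have the same triple $(h,N,[\rho])$.
Apply Proposition \ref{prop:peel} to both with $\theta=\min(1,h/2)$.
The systems $\X^0$ and $\wt\X^0$ still have the invariants $N$ and $[\rho]$.
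Let $\D$ be Bernoulli of entropy $h-h(\B^0)-h(\wt\B^0)>0$.
Comparing entropies gives $\B^1\cong\wt\B^0\times\D$ and $\wt\B^1\cong\B^0\times\D$.
By Proposition \ref{prop:stable}, we have equivalences
\[
\X\ \cong\ \X^0\times\wt\B^0\times\D\ \cong\ \wt\X^0\times\B^0\times\D\ \cong\ \wt\X.
\]

{\bf Step 2: existence.}
Let $\R=\Z\times_\rho K/N$ be ergodic, and let $\sigma:K/N\to K$ be a Borel section.
Choose any Bernoulli system $\B_0$, and construct $\gamma$ and $S$ from $\F=\Z\times\B_0$.
Let $\Y$ be the product of $\F$ with the shift on $N^G$, equipped with Haar measure, and let $n(y)\in N$ be the coordinate at the identity.
Writing $f$ for the image of $y$ in $\F$, define
\[
a(y)\ =\ n(y)\,\sigma\big(\rho(\gamma(f),z)\big).
\]
Since $\Y$ is free and $S$ has the same orbits as $G$, the function $a$ extends to a cocycle $\alpha:G\times Y\to K$, which reduces to $\rho$ modulo $N$.
Put $\X=\Y\times_\alpha K$, and let $k_t$ be the $K$-coordinate of $S^tx$.

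Condition on $f$ and $k_0N$, which together generate the factor $\R\times\B_0$.
All the cosets $k_tN$ are then determined.
The variables $n(S^ty)$ are independent and Haar distributed, so the $k_t$ are independent and uniform in their cosets.
Therefore the variables $k_t\sigma(k_tN)^{-1}$ are i.i.d.\ and independent of $\R\times\B_0$, and together with that factor they determine $x$.
By Lemma \ref{lem:transfer}, $\X$ is relatively Bernoulli over $\R\times\B_0$, and hence over $\R$.

So $\X$ is ergodic, and by fact (1) it has the invariants $N$ and $[\rho]$.
To obtain entropy $h$, apply Proposition \ref{prop:peel} with $\theta\le h$, and multiply $\X^0$ by a Bernoulli system of entropy $h-h(\B^0)$.
\end{proof}

\subsection{Consequences}

When $\Z$ is trivial, $\rho$ is a homomorphism $G\to K/N$.
Ergodicity means that it has dense image, and cohomology means conjugacy.
Two extensions are called isomorphic if there is an isomorphism of the total systems that carries one base onto the other.

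\begin{corollary}\label{cor:iso}
The ergodic isometric extensions of Bernoulli systems are classified by entropy together with a tuple $(K,L,N,\rho)$.
Here $L\le K$ is closed and contains no nontrivial normal subgroup of $K$, the subgroup $N\le K$ is closed and normal, and $\rho:G\to K/N$ is a homomorphism with dense image.
Two tuples are identified when a continuous isomorphism $K\to\wt K$ takes $L$ to $\wt L$, $N$ to $\wt N$, and $\rho$ to a conjugate of $\wt\rho$.
\end{corollary}

\begin{proof}
Every ergodic isometric extension of $\B$ can be written as $\X=\B\times_\alpha K/L$, where $\B\times_\alpha K$ is ergodic and $L$ is as stated \cite{Zim76a}.
Let $N$ and $\rho$ be the invariants of $\B\times_\alpha K$.
By Theorem \ref{thm:class}, all the data occur, and identified data give isomorphic extensions.

For the converse, we recall why $\X\to\B$ determines the tower $\B\times_\alpha K\to\X\to\B$.
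The ergodic components of the countable relatively independent power of $\X$ over $\B$ correspond to the orbits of $K$ in $(K/L)^{\mathbb N}$.
Almost every sequence is dense in $K/L$ and so has trivial stabilizer.
Hence almost every component, with its projection to the first coordinate, is a copy of the tower.
By ergodicity, $K$ is the group of all automorphisms of $\B\times_\alpha K$ over $\B$, and $L$ is the subgroup of those over $\X$.
An isomorphism of extensions therefore lifts to the towers and identifies the pairs $(K,L)$.
By Lemma \ref{lem:normal}, it identifies the remaining invariants as well.
\end{proof}

\begin{corollary}\label{cor:cent}
Every compact metrizable group embeds continuously in the centralizer of every Bernoulli system, and the embedding is unique up to conjugation in the centralizer.
\end{corollary}

\begin{proof}
Let $\B$ be Bernoulli.
Theorem \ref{thm:class} provides a $K$-extension with $N=K$ and entropy $h(\B)$.
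By Theorem \ref{thm:split}, its total system is isomorphic to $\B$, which gives an embedding.

Given any embedding, the stabilizer in $K$ of a point is $G$-invariant and hence almost surely constant.
Since the embedding is injective, this constant is trivial.
So $\B$ is a $K$-extension of $\B/K$, which is a Bernoulli system of the same entropy.
Since $\B$ is weakly mixing, we have $N=K$.
By Theorem \ref{thm:class}, any two embeddings are intertwined by an automorphism of $\B$.
\end{proof}

\end{document}
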